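\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dd}{\mathrm d}

\title{Finite-gap Hessenberg matrices:\\ The Isospectral Torus and Rakhmanov's Theorem in the Complex Plane}
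\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Denisov--Rakhmanov theorem for polynomials orthogonal on an arbitrary finite system of Ahlfors-regular curves and arcs in the plane. Suppose that a measure has positive density almost everywhere on the outer boundary of such a system and has only isolated mass points outside. Then every right limit of its Hessenberg matrix lies on an isospectral torus, which is given by the functional model familiar from finite-gap CMV matrices. No Szeg\H o condition is imposed, and the measure is arbitrary inside the curves. For a single curve or arc we obtain Rakhmanov's theorem: the ratio of consecutive orthonormal polynomials converges to the exterior conformal map. The main step is an extension of Remling's theorem whose proof uses neither Weyl functions nor transfer matrices.
\end{abstract}

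\section{Introduction and main results}

The isospectral torus of a finite union of circular arcs plays two roles. First, it is an explicit family of almost-periodic CMV matrices. These are described by a functional model \cite{PY} and, as Christiansen, Eichinger and VandenBoom showed \cite{CEV}, become periodic in suitable rational coordinates. Second, it is an attractor. The recursion coefficients of every measure with this essential support and an almost everywhere positive density approach it. We show that the second role does not depend on the circle. It persists for general curves and arcs, where orthogonal polynomials need not obey any recurrence of finite length.

We state the results first for matrices and then for polynomials.

\subsection{Finite-gap Hessenberg matrices}

Let $\mu$ be a probability measure on $\C$ with compact, infinite support. Let $p_n(z)=\gamma_nz^n+\cdots$, $\gamma_n>0$, be its orthonormal polynomials. Multiplication by $z$ is represented by the Hessenberg matrix
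\[
H_{jk}=\int z\,p_k\overline{p_j}\,\dd\mu,\qquad H_{jk}=0\ \text{ for } j>k+1,\qquad H_{n,n-1}=a_n:=\gamma_{n-1}/\gamma_n .
\]
A \emph{right limit} of $H$ is an entrywise limit of $(H_{n+j,n+k})_{j,k\in\Z}$ along a sequence $n\to\infty$. We write $\cH^1$ for length (one-dimensional Hausdorff measure).

\begin{definition}[Admissible domains]
A domain $\Omega\subset\overline\C$ containing $\infty$ is \emph{admissible} if $\E=\overline\C\setminus\Omega$ has finitely many components $\E_0,\dots,\E_g$, none of them a point, and $\Gamma=\partial\Omega$ is Ahlfors regular:
\[
\cH^1\bigl(\Gamma\cap B(z,r)\bigr)\le Cr,\qquad z\in\C,\ r>0 .
\]
We write $\mu\in\cM(\Omega)$ if $\supp\mu$ has no accumulation point in $\Omega$. We denote by $w$ the density of the absolutely continuous part of $\mu$ with respect to $\cH^1|_\Gamma$.
\end{definition}

Thus $\Gamma$ may be any finite system of mutually exterior Lipschitz or piecewise smooth Jordan curves and arcs. Corners, cusps and branch points are allowed.

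Let $\tG$ be the two-sided boundary of $\Omega$, in which a point of $\Gamma$ is counted once for each side from which $\Omega$ reaches it (Section \ref{sec:boundary}). Let $\omega$ be harmonic measure at $\infty$ on $\tG$. Its image on $\Gamma$ is the equilibrium measure of $\E$. With $G(z,y)$ the Green function of $\Omega$, let $\Phi$ be the multivalued analytic function such that
\[
\log|\Phi(z)|=G(z,\infty),\qquad \Phi(z)\sim z/\capa(\E)\quad (z\to\infty).
\]
The unitary characters of $\pi_1(\Omega)$ form a $g$-dimensional torus, which we write additively. Let $\chi$ be the character of $\Phi$. For a character $\alpha$, let $H^2(\alpha)$ be the Hardy space of multivalued analytic functions on $\Omega$ with character $\alpha$, with the norm of $L^2(\omega)$. Let $K^\alpha$ be its reproducing kernel at $\infty$, normalized by $\|K^\alpha\|=1$ and $K^\alpha(\infty)>0$; see \cite{Widom}.

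\begin{definition}[Isospectral torus]
For a character $\alpha$ and $j,k\in\Z$, put
\[
e_k^\alpha=\Phi^kK^{\alpha-k\chi},\qquad H^\alpha_{jk}=\int_{\tG} z\,e_k^\alpha\overline{e_j^\alpha}\,\dd\omega .
\]
The \emph{isospectral torus} of $\Omega$ is the set $\cT(\Omega)$ of all matrices $H^\alpha$.
\end{definition}

By the reproducing property, the $e_k^\alpha$ are orthonormal, $H^\alpha$ is a two-sided Hessenberg matrix, and
\begin{equation}\label{eq:shift}
H^\alpha_{j+1,k+1}=H^{\alpha-\chi}_{jk},\qquad H^\alpha_{1,0}=\capa(\E)\,\frac{K^\alpha(\infty)}{K^{\alpha-\chi}(\infty)} .
\end{equation}
For $\E\subset\R$ this is the functional model of Sodin and Yuditskii \cite{SY}. For circular arcs it is the Hessenberg counterpart of the model used in \cite{PY,CEV}. Our main result is the following.

\begin{theorem}[Denisov--Rakhmanov theorem in the plane]\label{t:main}
Let $\Omega$ be admissible, let $\mu\in\cM(\Omega)$, and suppose that $w>0$ almost everywhere on $\Gamma$. Then every sequence $n\to\infty$ has a subsequence along which, for some character $\alpha$ and all $j,k\in\Z$:
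\begin{itemize}
\item[(i)] $p_{n+j}\overline{p_{n+k}}\,\dd\mu$ converges weakly to the image on $\Gamma$ of $e_j^\alpha\overline{e_k^\alpha}\,\dd\omega$;
\item[(ii)] $H_{n+j,n+k}\to H^\alpha_{jk}$;
\item[(iii)] $p_{n+k}/p_n\to e_k^\alpha/e_0^\alpha$ locally uniformly in $\Omega\setminus(\supp\mu\cup\{\infty\}\cup Z)$, where $Z$ is a set of at most $g$ points.
\end{itemize}
In particular, every right limit of $H$ belongs to $\cT(\Omega)$.
\end{theorem}

\begin{remarks}
(i) Nothing is assumed about the singular part of $\mu$ on $\Gamma$, or about $\mu$ in the interior of $\E$. The mass points in $\Omega$ may accumulate anywhere on $\Gamma$ and need not satisfy a Blaschke condition.

(ii) We make no claim for infinitely connected domains, or for rectifiable boundaries that are not Ahlfors regular.
\end{remarks}

Behind Theorem \ref{t:main} is a local statement, which holds for every $\mu\in\cM(\Omega)$. Write
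\[
\cC\nu(z)=\int\frac{\dd\nu(y)}{z-y}
\]
for the Cauchy transform of a measure $\nu$. Let $\bn$ be the unit normal on $\tG$ pointing into $\Omega$, viewed as a complex number.

\begin{theorem}[Limits are reflectionless]\label{t:refl}
Let $\Omega$ be admissible, let $\mu\in\cM(\Omega)$, and put $\Sigma=\{w>0\}$. If $\sigma$ is a weak limit point of $|p_n|^2\dd\mu$, then the boundary values of $\cC\sigma$ from $\Omega$ satisfy
\[
\bn\,\cC\sigma\ge0\quad\text{almost everywhere on the part of $\tG$ lying over $\Sigma$.}
\]
If $\Sigma$ has positive length, then $\inf_n a_n>0$.
\end{theorem}

In electrostatic terms, the field of the charge $\sigma$ has no tangential component on $\Sigma$. When $\E$ is a real interval, $\bn=\pm i$. The statement then says that the diagonal Green functions of all right limits are purely imaginary on the absolutely continuous spectrum, which is Remling's theorem \cite{Remling}.

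\subsection{Consequences for orthogonal polynomials}

If $g=0$, there is only the trivial character, $K^0\equiv1$, and $\Phi$ is the conformal map of $\Omega$ onto the exterior of the unit disk. The torus is then a single Toeplitz matrix.

\begin{theorem}[Rakhmanov's theorem for curves and arcs]\label{t:rakh}
Let $\Omega$ be admissible and simply connected; for instance, let $\Gamma$ be an Ahlfors-regular Jordan curve or arc. If $\mu\in\cM(\Omega)$ and $w>0$ almost everywhere on $\Gamma$, then
\[
\lim_{n\to\infty}\frac{\gamma_n}{\gamma_{n+1}}=\capa(\E),\qquad \lim_{n\to\infty}\frac{p_{n+1}(z)}{p_n(z)}=\Phi(z),
\]
the latter locally uniformly in $\Omega\setminus(\supp\mu\cup\{\infty\})$. The measures $|p_n|^2\dd\mu$ converge weakly to the equilibrium measure. Moreover, $H_{n+j,n+k}$ converges to the coefficient of $\xi^{j-k}$ in the Laurent series of $\Phi^{-1}(\xi)$.
\end{theorem}

For several components we have the following.

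\begin{corollary}\label{c:double}
Under the assumptions of Theorem \ref{t:main}:
\begin{itemize}
\item[(i)] The limit functions in Theorem \ref{t:main}(iii) extend meromorphically to the Schottky double of $\Omega$.
\item[(ii)] If all components of $\E$ have equilibrium measure in $N^{-1}\Z$, then, for all $j,k$,
\[
H_{n+N+j,n+N+k}-H_{n+j,n+k}\to0,\qquad a_{n+1}\cdots a_{n+N}\to\capa(\E)^N .
\]
\end{itemize}
\end{corollary}

For circular arcs the double is a two-sheeted cover of the $z$-sphere, so the functions in (i) satisfy quadratic equations over $\C(z)$. Thus (i) is a planar counterpart of the quadratic irrationality established in \cite{CEV}.

\subsection{Methods and structure of the paper}

Rakhmanov \cite{Rakh} proved Theorem \ref{t:rakh} for measures on the circle or an interval; see also \cite{MNT}. Circular arcs were treated in \cite{BL}, and Denisov \cite{Denisov} allowed infinitely many real mass points outside an interval. Damanik, Killip and Simon \cite{DKS} obtained the periodic case from their Magic Formula. Remling \cite{Remling} obtained the general real finite-gap case from the value distribution theory of \cite{BP}; see \cite{BRZ} for CMV matrices and \cite{CF} for a recent matrix-valued version. These arguments rest on the three-term recurrence or the Szeg\H o recursion.

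For other curves, Widom's strong asymptotics \cite{Widom} give ratio asymptotics when the curves are smooth and $\mu$ satisfies the Szeg\H o condition. Related results are known for area measures \cite{SS}, and along subsequences of density one for regular measures on the disk \cite{Sim1}. The link between ratio asymptotics and Hessenberg matrices is developed in \cite{Sim2}. We know of no earlier theorem under the sole condition $w>0$ for, say, an ellipse or a triangle.

Our argument is easiest to see on the real line. Put $q_n=\cC(p_n\mu)$, so that $p_nq_n=\cC(p_n^2\mu)$. On the boundary $\operatorname{Im}q_n=-\pi p_nw$, and therefore
\[
-2\pi w\operatorname{Re}(p_nq_n)=\operatorname{Im}(q_n^2).
\]
The function $q_n^2$ is analytic and tends to zero in the upper half-plane. One would like to conclude that the left side tends to zero in some sense, but $w$ is only measurable and weak limits in $L^1$ are not available. We use instead almost everywhere limits of Ces\`aro means, which exist by Koml\'os' theorem. We identify them by a lemma of Khinchin--Ostrowski type. The compatibility of Hardy classes with such limits is a known principle in harmonic analysis; compare \cite{God,JJ}. The resulting argument is local, and it survives on curves because a rectifiable curve is almost everywhere nearly straight.

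Section 2 concerns boundary values of Cauchy transforms. Section 3 contains the local argument. In Section 4 we recover the functional model from the limiting data, and Section 5 completes the proofs. The quoted results from harmonic analysis are stated in Appendix A.

\section{Boundary values of Cauchy transforms}

Throughout, $\Omega$ is admissible. This section sets up its boundary and proves three lemmas on Hardy classes.

\subsection{The two-sided boundary}\label{sec:boundary}

Let $\psi_i$ map $\{|\xi|>1\}\cup\{\infty\}$ conformally onto $\overline\C\setminus\E_i$, fixing $\infty$. Since $\partial\E_i$ has finite length, the following facts are classical \cite[Chapters 6 and 10]{Pom}. The map $\psi_i$ extends continuously to the unit circle and is absolutely continuous there. The derivative $\psi_i'$ is of class $H^1$ near the circle. At almost every point, $\psi_i$ has a finite nonzero angular derivative, which agrees with the derivative along the circle.

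We attach these $g+1$ circles to $\Omega$, using $\xi$ as the boundary coordinate. The result is a compact bordered Riemann surface. Its border is $\tG$, and the $\psi_i$ define a projection $\pr:\tG\to\Gamma$. With $\xi=e^{i\theta}$, arc length and the normal are
\[
\dd s=|\psi_i'|\,\dd\theta,\qquad \bn=\xi\psi_i'/|\psi_i'| .
\]
The measures $\dd s$, $\dd\theta$ and $\omega$ have the same null sets.

At a point with nonzero angular derivative, the image of the radius arrives at $\Gamma$ along the normal. The images of wide Stolz angles contain small sectors about $\bn$ of opening close to $\pi$. Since $\psi_i$ is injective, two such points with the same projection have opposite normals. In particular, almost every point of $\Gamma$ has one or two preimages.

Boundary values on $\tG$ are radial limits in the coordinate $\xi$. To a function $F$ with boundary values we associate
\[
[F]:=\frac1{2\pi}F\,\bn\,\dd s=F(\psi_i(\xi))\,\xi\psi_i'(\xi)\,\frac{\dd\theta}{2\pi}.
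\]
Its density need not be integrable. If $\omega_y$ is harmonic measure at $y\in\Omega$, then $[2\partial_zG(\cdot,y)]=\omega_y$. For finite $y$ we have
\[
G(z,y)=\int\log|z-x|\,\dd\omega_y(x)-\log|z-y|+G(y,\infty).
\]
Hence
\begin{equation}\label{eq:green}
[\Phi'/\Phi]=\omega,\qquad \Bigl[\cC(\pr_*\omega_y)-\frac1{z-y}\Bigr]=\omega_y .
\end{equation}

Suppose $F$ is analytic in $\Omega\setminus\{\infty\}$, meromorphic at $\infty$, and each $(F\circ\psi_i)\psi_i'$ is of class $H^1$ near the circle. Then Cauchy's theorem gives
\begin{equation}\label{eq:cauchy}
\int_{\tG}[F]=\text{the coefficient of $z^{-1}$ in the expansion of $F$ at }\infty .
\end{equation}

\subsection{Three lemmas on Hardy classes}

As usual, $\|F\|_{H^p(\Omega)}^p$ is the value at $\infty$ of the least harmonic majorant of $|F|^p$.

\begin{lemma}\label{l:Hp}
There are $p>0$ and $C$ such that $\|\cC\nu\|_{H^p(\Omega)}\le C\|\nu\|$ for all finite complex measures $\nu$ on $\E$.
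\end{lemma}

\begin{proof}
By Theorem \ref{t:zin}, $|\psi_i'|^{-\epsilon}$ is integrable for some $\epsilon>0$. For a Borel set $B\subset\Gamma$, the integral of $|\psi_i'|$ over $\psi_i^{-1}(B)$ is at most $2\cH^1(B)$. H\"older's inequality and the monotonicity of harmonic measure in the domain give
\begin{equation}\label{eq:Ainf}
\omega(\pr^{-1}B)\le C\,\cH^1(B)^\kappa,\qquad \kappa=\epsilon/(1+\epsilon).
\end{equation}
Let $N\nu$ be the maximal function of Theorem \ref{t:david}. That theorem and \eqref{eq:Ainf} yield
\[
\int(N\nu)^p\,\dd\omega\le C\|\nu\|^p,\qquad 0<p<\kappa .
\]

Let $z\in\Omega$ be finite and put $d=\operatorname{dist}(z,\E)$. The components of $\E$ are finitely many nondegenerate continua. By Beurling's estimate there is thus a constant $A$, independent of $z$, such that the part of $\Gamma$ in $B(z,Ad)$ has $\omega_z$-measure at least $1/2$.

Let $\zeta$ be in that part, and split $\cC\nu(z)$ at $|y-\zeta|=2Ad$. The near part is at most $d^{-1}|\nu|(\overline{B}(\zeta,2Ad))$. In the far part, replacing $z$ by $\zeta$ changes the kernel by at most $2Ad\,|y-\zeta|^{-2}$. Hence $|\cC\nu(z)|\le CN\nu(\zeta)$, and so
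\[
|\cC\nu(z)|^p\le 2C^p\int(N\nu)^p\,\dd\omega_z .
\]
The right side is the required harmonic majorant.
\end{proof}

The next lemma is a form of the Khinchin--Ostrowski theorem.

\begin{lemma}\label{l:KO}
Let $F_n$ be bounded in $H^p$ of the unit disk, $p>0$, and let $F_n\to F$ locally uniformly. If the boundary values of $F_n$ converge to a finite function $h$ almost everywhere on a measurable set $A$, then $h=F$ almost everywhere on $A$. The same holds in the upper half-plane and in $\Omega$.
\end{lemma}

\begin{proof}
Since $F\in H^p$, we may assume $F=0$. Let $b_n$ be the outer function with $|b_n|=1/\max(1,|F_n|)$ on the circle and $b_n(0)>0$. The $H^p$ bound gives $\inf b_n(0)>0$. Along a subsequence, therefore, $b_n\to b\in H^\infty$ weak-$*$ with $b\not\equiv0$. In particular $b\ne0$ almost everywhere.

The functions $b_nF_n$ are bounded by $1$ and tend to zero locally uniformly, hence weak-$*$ on the circle. On a subset of $A$ where $h$ is bounded and $F_n\to h$ uniformly, they also tend weak-$*$ to $bh$. By Egorov's theorem, $h=0$ almost everywhere on $A$.

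The half-plane case follows by a conformal map. For $\Omega$, restrict to simply connected subdomains bordering on arcs of $\tG$.
\end{proof}

\begin{lemma}\label{l:reflect}
Let $R=L+\cC\sigma$, where $L$ is a polynomial and $\sigma$ is a finite measure on $\E$. If $[R]$ is real and integrable, then the differential $R\,\dd z$ continues analytically across $\tG$, and $\int[R]=\sigma(\E)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:Hp} and H\"older's inequality, $\xi\psi_i'(\xi)R(\psi_i(\xi))$ is of class $H^{p'}$ near the circle for some $p'>0$. Its boundary values are integrable, so it is of class $H^1$ by Smirnov's theorem. They are also real, so the reflection principle applies. The last claim is \eqref{eq:cauchy}.
\end{proof}

\section{Direct spectral theory}

This section contains the main step. We formulate it for general sequences of polynomials, since we shall apply it to linear combinations of the $p_n$. Fix $\mu\in\cM(\Omega)$ and let $\Sigma=\{w>0\}$.

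\begin{proposition}\label{p:key}
Let $f_n$ be polynomials that tend to zero weakly in $L^2(\mu)$. Suppose that $|f_n|^2\mu\to\sigma$ weakly, and that
\begin{equation}\label{eq:Ln}
L_n(z)=\int\frac{f_n(z)-f_n(y)}{z-y}\,\overline{f_n(y)}\,\dd\mu(y)
\end{equation}
converges to a polynomial $L$ uniformly on $\Gamma$. Then $\sigma$ is supported on $\E$, and $R=L+\cC\sigma$ satisfies
\[
[R]\ge0\ \text{ a.e. on }\pr^{-1}\Sigma,\qquad \int_{\pr^{-1}B}[R]\le\sigma(B)\ \text{ for Borel sets }B\subset\Sigma .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: sweeping out the mass points.}
Let $y_1,y_2,\dots$ be the points of $\supp\mu\cap\Omega$, and put $m_{n,i}=|f_n(y_i)|^2\mu(\{y_i\})$. Weak convergence gives $m_{n,i}\to0$ for each $i$. Every compact subset of $\Omega$ contains only finitely many $y_i$, so $\sigma$ is supported on $\E$.

For each $n$, let $\mu_n$ be obtained from $\mu$ by discarding all but finitely many of the $y_i$. Let $\widetilde L_n$ be defined by \eqref{eq:Ln} with $\mu_n$ in place of $\mu$. We retain enough points to ensure that
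\[
\int|f_n|^2\,\dd(\mu-\mu_n)\le 1/n,\qquad |L_n-\widetilde L_n|\le1/n\ \text{ on }\Gamma .
\]
Summing over the retained points, put
\[
\beta_n=\sum_i m_{n,i}\,\omega_{y_i},\qquad \sigma_n=|f_n|^2\mu|_\E+\pr_*\beta_n,\qquad R_n=L_n+\cC\sigma_n .
\]
The $\sigma_n$ are positive measures on $\E$ of bounded mass. Since $\Omega$ is regular for the Dirichlet problem, $\pr_*\omega_y-\delta_y\to0$ weakly as $y$ approaches $\Gamma$. Together with $m_{n,i}\to0$, this gives $\sigma_n\to\sigma$ weakly.

Let $q_n=\cC(\overline{f_n}\mu_n)$. Then $f_nq_n=\widetilde L_n+\cC(|f_n|^2\mu_n)$, and \eqref{eq:green} gives
\begin{equation}\label{eq:Rn}
[R_n]=[f_nq_n]+\beta_n+[L_n-\widetilde L_n].
\end{equation}

\emph{Step 2: localization.}
Call a compact set $S\subset\Sigma$ \emph{simple} if
\begin{itemize}
\item $S$ lies on a $C^1$ arc $z(t)$, $t\in I$, as in Theorem \ref{t:cald};
\item $\mu|_S=w\,\cH^1|_S$, and $w$ and $1/w$ are bounded on $S$.
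\end{itemize}
Since $\Gamma$ is rectifiable, it is covered by countably many such arcs up to a set of zero length. By inner regularity, every Borel subset of $\Sigma$ is, up to zero length, a countable disjoint union of simple sets. It therefore suffices to prove both assertions for $B=S$ simple.

We identify $S$ with its set of parameters $t$. The arc and $\Gamma$ have the same tangent at almost every point of $S$. By Section \ref{sec:boundary}, $\pr^{-1}S$ is then, up to null sets, the disjoint union of copies of two measurable sets $S^\pm\subset S$. On $S^\pm$ we have $\bn=\pm iz'(t)$ and $\dd s=\dd t$.

We claim that the boundary values satisfy
\begin{equation}\label{eq:local}
q_n-\cC(\overline{f_n}\mu|_S)\to0\quad\text{in measure on }\pr^{-1}S .
\end{equation}
Write $\overline{f_n}\mu_n=g_n\mu$. By the choice of $\mu_n$, the sequence $g_n$ also tends to zero weakly in $L^2(\mu)$. Given $\epsilon>0$, choose a compact set $S'$ disjoint from $S$ such that $\mu(\C\setminus(S\cup S'))<\epsilon^2$.

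For $\zeta$ in a small closed neighborhood of $S$, the functions $1_{S'}(y)/(\zeta-y)$ form a compact subset of $L^2(\mu)$. Hence $\cC(g_n\mu|_{S'})\to0$ uniformly near $S$.

By the Cauchy--Schwarz inequality, the restriction of $g_n\mu$ to $\C\setminus(S\cup S')$ has total variation at most $C\epsilon$. It consists of a measure on $\E$ and finitely many atoms in $\Omega$. Apply Lemma \ref{l:Hp} to the former, and Theorem \ref{t:david} with \eqref{eq:Ainf} to the latter. The boundary values of the Cauchy transform of this restriction are then small in measure when $\epsilon$ is small, uniformly in $n$. This proves \eqref{eq:local}.

\emph{Step 3: a quadratic identity.}
Define $u_n(t)=f_n(z(t))\,w(z(t))$ on $S$, and $u_n=0$ elsewhere on $\R$. Then $u_n\to0$ weakly in $L^2(\R)$, and
\[
\cC(\overline{f_n}\mu|_S)(\zeta)=\int\frac{\overline{u_n(t)}\,\dd t}{\zeta-z(t)} .
\]
Let $\Pi_\pm$ be the Riesz projections and put $u_n^\pm=\Pi_\pm u_n$. Note that $\Pi_\pm\overline{u_n}=\overline{u_n^\mp}$. A compact operator maps $\overline{u_n}$ to a sequence tending to zero in norm. Thus Theorem \ref{t:cald} and \eqref{eq:local} give
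\[
\frac{\bn\,q_n}{2\pi}=\overline{u_n^\mp}+o(1)\quad\text{on }S^\pm .
\]
Here and below, $o(1)$ tends to zero in measure.

On $S$ we have $f_n=(u_n^++u_n^-)/w$, and this is bounded in $L^2(S)$. Multiplication by $f_n$ therefore preserves convergence to zero in measure. Let $X_n^\pm$ and $b_n^\pm\ge0$ be the densities of $[R_n]$ and $\beta_n$ on $S^\pm$. By \eqref{eq:Rn},
\begin{equation}\label{eq:quad}
X_n^+=\frac{|u_n^-|^2+c_n}{w}+b_n^++o(1),\qquad
X_n^-=\frac{|u_n^+|^2+\overline{c_n}}{w}+b_n^-+o(1),
\end{equation}
where $c_n=u_n^+\overline{u_n^-}$.

Both factors of $c_n$ belong to $H^2$ of the upper half-plane and tend to zero weakly. Hence $c_n$ is bounded in $H^1$ of the upper half-plane and tends to zero locally uniformly there.

\emph{Step 4: Ces\`aro limits.}
Pass to a subsequence along which the terms $o(1)$ in \eqref{eq:quad} tend to zero almost everywhere. The sequences $|u_n^\pm|^2$, $c_n$ and $b_n^\pm$ are bounded in $L^1$. By Theorem \ref{t:kom}, along a further subsequence their Ces\`aro means converge almost everywhere, say to $Y^\pm\ge0$, $c$ and $b^\pm\ge0$.

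The means of $c_n$ are bounded in $H^1$ and tend to zero locally uniformly. So $c=0$ by Lemma \ref{l:KO}. It follows that the means of $X_n^\pm$ converge almost everywhere on $S^\pm$ to
\[
X^\pm=Y^\mp/w+b^\pm\ge0 .
\]
It also follows that the means of $|u_n|^2=|u_n^+|^2+|u_n^-|^2+2\operatorname{Re}c_n$ converge to $Y^++Y^-$.

The means of $\cC\sigma_n$ are Cauchy transforms of measures on $\E$ of bounded mass. By Lemma \ref{l:Hp} they are bounded in $H^p(\Omega)$, and they converge to $\cC\sigma$ locally uniformly. Since $L_n\to L$ uniformly on $\Gamma$, Lemma \ref{l:KO} shows that $X^\pm$ is the density of $[R]$ on $S^\pm$. Thus $[R]\ge0$ on $\pr^{-1}S$.

Finally, by Fatou's lemma applied to the means,
\[
\int_{\pr^{-1}S}[R]\le\limsup_{n\to\infty}\Bigl(\int_S\frac{|u_n|^2}{w}\,\dd t+\beta_n(\pr^{-1}S)\Bigr)=\limsup_{n\to\infty}\sigma_n(S)\le\sigma(S).
\]
The last inequality holds because $S$ is compact.
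\end{proof}

\section{The functional model}

We now characterize the functional model by properties that the limits of products of polynomials and functions of the second kind will turn out to have.

\begin{proposition}\label{p:model}
Let $R_{jk}$, $j,k\in\Z$, be analytic in $\Omega\setminus\{\infty\}$ and satisfy:
\begin{itemize}
\item[(a)] $R_{jk}(z)\sim c_{jk}z^{j-k-1}$ at $\infty$, with $c_{jk}>0$ and $c_{kk}=1$;
\item[(b)] $R_{jk}R_{lm}=R_{jm}R_{lk}$ for all indices;
\item[(c)] each $R_{jk}\,\dd z$ continues analytically across $\tG$, and $\overline{[R_{jk}]}=[R_{kj}]$, $[R_{kk}]\ge0$.
\end{itemize}
Then there is a character $\alpha$ such that
\[
R_{k0}/R_{00}=e_k^\alpha/e_0^\alpha,\qquad [R_{jk}]=e_j^\alpha\overline{e_k^\alpha}\,\omega .
\]
The differentials $R_{jk}\,\dd z$ extend meromorphically to the Schottky double, and $R_{00}$ has at most $g$ zeros in $\Omega\setminus\{\infty\}$.
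\end{proposition}

\begin{proof}
By (c), reflection of $R_{kj}\,\dd z$ continues $R_{jk}\,\dd z$ to the double, which has genus $g$. The differential $R_{00}\,\dd z$ has two simple poles there, and hence $2g$ zeros. They are placed symmetrically, so at most $g$ of them lie in $\Omega$.

For finite $y\in\Omega$, put $m(y)=\min_k\ord_yR_{0k}$. This vanishes unless $R_{00}(y)=0$. Let $h\ge0$ be defined on $\tG$ by $[R_{00}]=h\,\omega$. It is real analytic and has finitely many zeros, all of even order. Define a multivalued analytic function $U$ by $U(\infty)>0$ and
\[
\log|U(z)|=\frac12\int\log h\,\dd\omega_z-\sum_y m(y)\,G(z,y).
\]
Let $\alpha$ be its character. Then $U$ vanishes to order exactly $m(y)$ at $y$, and $|U|^2=h$ on $\tG$. Moreover, $U$ continues analytically across $\tG$. Indeed, near a zero $\xi_0$ of $h$ of order $2l$, it is $(\xi-\xi_0)^l$ times a nonvanishing function whose boundary modulus is real analytic.

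Put
\[
u_k=U\,R_{k0}/R_{00},\qquad v_k=R_{0k}/U .
\]
By (b), $u_jv_k=R_{jk}$. The definition of $m$ shows that $v_k$ has no finite poles in $\Omega$. It also shows that for each finite $y$, some $v_k$ does not vanish at $y$. So no $u_j$ has a finite pole in $\Omega$.

On $\tG$, (c) gives $\overline{R_{k0}/R_{00}}=R_{0k}/R_{00}$. Since $|U|^2\omega=[R_{00}]$, we obtain
\begin{equation}\label{eq:dual}
\overline{u_k}\,\omega=[v_k],\qquad u_j\overline{u_k}\,\omega=[R_{jk}] .
\end{equation}
The functions $u_k$ and the differentials $v_k\,\dd z$ are meromorphic across $\tG$. By \eqref{eq:dual} they are bounded on $\tG$, so they have no poles there.

By (a), $\Phi^{-k}u_k$ is analytic and positive at $\infty$. Thus $\Phi^{-k}u_k\in H^2(\alpha-k\chi)$. Its squared norm is $\int[R_{kk}]=1$, by \eqref{eq:dual} and \eqref{eq:cauchy}.

Also by (a), $\Phi^kv_k=O(1/z)$ at $\infty$. For $F\in H^2(\alpha-k\chi)$, the function $F\Phi^kv_k$ is single-valued. Since $|\Phi|=1$ on $\tG$, \eqref{eq:dual} and \eqref{eq:cauchy} give
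\[
\int F\,\overline{\Phi^{-k}u_k}\,\dd\omega=\int[F\Phi^kv_k]=F(\infty)\lim_{z\to\infty}z\Phi^k(z)v_k(z).
\]
So $\Phi^{-k}u_k$ is a multiple of the reproducing kernel at $\infty$. It has norm one and is positive at $\infty$, so it equals $K^{\alpha-k\chi}$. Hence $u_k=e_k^\alpha$, and the claims follow from \eqref{eq:dual} and the definition of $u_k$.
\end{proof}

\section{Proofs of the main theorems}

Let $Q_k=\cC(\overline{p_k}\mu)$ be the functions of the second kind, and put
\[
L_{mk}(z)=\int\frac{p_m(z)-p_m(y)}{z-y}\,\overline{p_k(y)}\,\dd\mu(y).
\]
Off $\supp\mu$ we have
\begin{equation}\label{eq:pQ}
p_mQ_k=L_{mk}+\cC(p_m\overline{p_k}\mu),\qquad p_m(z)Q_k(z)\sim\frac{\gamma_m}{\gamma_k}z^{m-k-1}\quad(z\to\infty).
\end{equation}
Orthogonality gives $L_{mk}=0$ for $m\le k$. The expansion $zp_m=\sum_{i\le m+1}H_{im}p_i$ gives
\begin{equation}\label{eq:Lrec}
a_{m+1}L_{m+1,k}=zL_{mk}+\delta_{mk}-\sum_{k<i\le m}H_{im}L_{ik},\qquad m\ge k .
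\end{equation}
In particular, $L_{k+1,k}=1/a_{k+1}$.

\begin{proof}[Proof of Theorem \ref{t:refl}]
An orthonormal sequence tends to zero weakly. The first assertion is therefore Proposition \ref{p:key} with $f_n=p_n$ and $L_n=0$, taken along a subsequence.

Suppose that $\Sigma$ has positive length and that $a_{n+1}\to0$ along a subsequence. We may assume $|p_n|^2\mu\to\sigma$ along it. For $\lambda\in\C$, put $f_n=p_n+\lambda a_{n+1}p_{n+1}$. Then $|f_n|^2\mu\to\sigma$, and $L_n=\lambda$ in \eqref{eq:Ln}. By Proposition \ref{p:key}, $\bn(\lambda+\cC\sigma)$ is real almost everywhere over $\Sigma$. Taking $\lambda=0,1,i$ shows that both $\bn$ and $i\bn$ are real on a set of positive measure. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose a subsequence along which, for all $j,k$, the measures $p_{n+j}\overline{p_{n+k}}\,\mu$ converge weakly, say to $\sigma_{jk}$. The entries $H_{n+j,n+k}$ then converge as well.

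By Theorem \ref{t:refl}, the $a_n$ are bounded away from zero. So \eqref{eq:Lrec} shows, by induction on $j-k$, that the polynomials $L_{n+j,n+k}$ have bounded degree and converge to a polynomial $L^\infty_{jk}$. The measures $\sigma_{jk}$ live on $\E$, because $p_n$ tends to zero at each mass point. Put
\[
R_{jk}=L^\infty_{jk}+\cC\sigma_{jk}.
\]
By \eqref{eq:pQ},
\begin{equation}\label{eq:conv}
p_{n+j}Q_{n+k}\to R_{jk}\quad\text{locally uniformly in }\Omega\setminus(\supp\mu\cup\{\infty\}).
\end{equation}
This gives property (b) of Proposition \ref{p:model}. It also gives (a), with $c_{jk}=\lim\gamma_{n+j}/\gamma_{n+k}\in(0,\infty)$.

Let $x=(x_j)$ be a finitely supported complex sequence, and put $f_n=\sum_jx_jp_{n+j}$. Proposition \ref{p:key} applies with
\[
\sigma^x=\sum_{j,k}x_j\overline{x_k}\,\sigma_{jk},\qquad R^x=\sum_{j,k}x_j\overline{x_k}\,R_{jk}.
\]
Since $w>0$ almost everywhere, it shows that $[R^x]\ge0$ almost everywhere on $\tG$ and that $\pr_*[R^x]\le\sigma^x$. In particular, $[R^x]$ is integrable. By Lemma \ref{l:reflect}, $R^x\dd z$ continues analytically across $\tG$, and $[R^x]$ has the same total mass as $\sigma^x$. Hence $\pr_*[R^x]=\sigma^x$.

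Polarization in $x$ now gives property (c), together with $\pr_*[R_{jk}]=\sigma_{jk}$. Proposition \ref{p:model} provides a character $\alpha$ with
\[
\sigma_{jk}=\pr_*\bigl(e_j^\alpha\overline{e_k^\alpha}\,\omega\bigr).
\]
This is (i), and (ii) follows by integrating $z$. For (iii), let $Z$ be the set of finite zeros of $R_{00}$ in $\Omega$. It has at most $g$ points, and by \eqref{eq:conv},
\[
\frac{p_{n+k}}{p_n}=\frac{p_{n+k}Q_n}{p_nQ_n}\to\frac{R_{k0}}{R_{00}}=\frac{e_k^\alpha}{e_0^\alpha}
\]
locally uniformly in the stated region.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rakh}]
For $g=0$ we have $e_k^\alpha=\Phi^k$ and $Z=\emptyset$. The limits in Theorem \ref{t:main} do not depend on the subsequence, so they hold along the full sequence. Since $\Phi$ carries $\omega$ to $\dd\theta/2\pi$, the entry $H^0_{jk}$ is the coefficient of $\xi^{j-k}$ in $\Phi^{-1}$. In particular $H^0_{1,0}=\capa(\E)$.
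\end{proof}

\begin{proof}[Proof of Corollary \ref{c:double}]
The function $e_k^\alpha/e_0^\alpha=R_{k0}/R_{00}$ is a quotient of two meromorphic differentials on the double. This proves (i).

The hypothesis of (ii) means that $N\chi=0$. By \eqref{eq:shift}, every $H^\alpha$ is then $N$-periodic, and the product of $N$ consecutive subdiagonal entries telescopes to $\capa(\E)^N$. Now apply Theorem \ref{t:main}(ii).
\end{proof}

\appendix
\section{Results from harmonic analysis}

The first result combines David's theorem \cite{David} on the $L^2$-boundedness of the Cauchy integral on regular curves with Calder\'on--Zygmund theory for measures; see \cite[Chapter 2]{Tolsa}.

\begin{theorem}\label{t:david}
Let $\Omega$ be admissible. For a finite complex measure $\nu$ on $\C$, put
\[
N\nu(\zeta)=\sup_{r>0}\Bigl|\int_{|y-\zeta|>r}\frac{\dd\nu(y)}{\zeta-y}\Bigr|+\sup_{r>0}\frac{|\nu|(B(\zeta,r))}{r}.
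\]
Then $\cH^1\{\zeta\in\Gamma:N\nu(\zeta)>\lambda\}\le C\|\nu\|/\lambda$ for all $\lambda>0$.
\end{theorem}

\begin{theorem}[Zinsmeister \cite{Zin}]\label{t:zin}
Let $\psi$ be a Riemann map onto a simply connected domain with Ahlfors-regular boundary. Then $\log|\psi'|$ has bounded mean oscillation on the circle. Consequently, $|\psi'|^{-\epsilon}$ is integrable for some $\epsilon>0$.
\end{theorem}

Ahlfors regularity is M\"obius invariant, so it does not matter that our domains contain $\infty$. The second assertion is the John--Nirenberg inequality.

Let $\Pi_\pm$ be the orthogonal projections of $L^2(\R)$ onto the Hardy spaces of the upper and lower half-planes.

\begin{theorem}[\cite{Cal,FJR}]\label{t:cald}
Let $z(t)$, $t\in I$, be a compact $C^1$ arc parametrized by arc length, so short that the oscillation of $z'$ is below a fixed absolute constant. For $h\in L^2(I)$, the function
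\[
F(\zeta)=\int_I\frac{h(t)\,\dd t}{\zeta-z(t)}
\]
has nontangential limits $F^\pm$ from the sides $\pm iz'$ almost everywhere, and
\[
z'F^\pm=\mp2\pi i\,\Pi_\pm h+\mathcal Kh
\]
with a compact operator $\mathcal K$ on $L^2(I)$.
\end{theorem}

Here $\mathcal K$ has the kernel $z'(s)/(z(s)-z(t))-1/(s-t)$. This kernel is bounded when $z\in C^2$. By Calder\'on's commutator estimates, $\mathcal K$ depends norm-continuously on $z\in C^1$, which gives compactness in general.

\begin{theorem}[Koml\'os \cite{Kom}]\label{t:kom}
Every bounded sequence in $L^1$ of a finite measure space has a subsequence with the following property: the Ces\`aro means of all its further subsequences converge almost everywhere to one and the same integrable function.
\end{theorem}

\end{document}
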